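\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ah}{\widehat A}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{\bf\Large Almost Ricci-flat spin manifolds with non-zero $\Ah$-genus
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary: 53C20; Secondary: 53C27, 58J35, 57K40.
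\endgraf {\it Keywords and phrases}. Almost Ricci-flat manifold, $\Ah$-genus, Lichnerowicz formula, Kato's inequality, heat kernel, K3 surface.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine, up to homeomorphism, the closed spin four-manifolds with non-zero $\Ah$-genus which carry metrics of bounded diameter, Ricci curvature bounded below and almost non-negative scalar curvature. They are the manifolds $K3\,\#\,k(S^2\times S^2)$, $k\ge0$, and each of these is almost Ricci-flat. This disproves a conjecture of Lott, according to which only the K3 surface occurs. We also prove that an almost Ricci-flat manifold homeomorphic to $K3$ is hypersymplectic. In every dimension $4m\geq8$ we show that even a lower volume bound and a two-sided Ricci bound do not force the existence of a Ricci-flat metric.
\end{abstract}

\tableofcontents

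\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian spin manifold of dimension $n\in4\mathbb N$, with Dirac operator $D$ and non-negative Laplace--Beltrami operator $\Delta$. If $\Ah(M)\neq0$ and $\Scal\geq0$, then the index theorem and the Lichnerowicz formula give a parallel spinor, so $g$ is Ricci-flat. For $n=4$ the manifold is then a K3 surface \cite{Hi74}. We are concerned with the stability of this conclusion when $\Scal\geq-\ep$ and
\begin{align}\label{Ric}
\diam(M,g)\leq1,\qquad \Ric\geq-K.\tag{{\bf Ric}}
\end{align}
We call $M$ \emph{almost Ricci-flat} if it has metrics with $\|\Ric\|_\infty\diam^2$ arbitrarily small.

Gallot \cite{Ga83} and Gromov \cite{Gr82} proved that $|\Ah(M)|\leq2^{n/2-1}$ when the Ricci curvature is almost non-negative. Chen, Ge and Han \cite{CGH} showed that $\Ah(M)=0$ if in addition $\pi_1(M)$ is infinite. In dimension four, Kapovitch and Lott \cite{KL19} proved the following. If $\Ah(M)\ne0$, $\diam\leq1$, $\vol\geq v$, $|\Ric|\leq\Lambda$ and $\Scal\geq-\ep(v,\Lambda)$, then $M$ is diffeomorphic to $K3$. Lott \cite{Lo20} conjectured that the volume bound and the upper Ricci bound are superfluous.

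\medskip\noindent{\bf Conjecture.} {\it For every $K$ there is $\ep>0$ such that a closed connected spin four-manifold with $\Ah\neq0$, \eqref{Ric} and $\Scal\geq-\ep$ is diffeomorphic to $K3$.}\medskip

The difficulty is that such metrics may collapse, with no control of the full curvature tensor. In their study of covariant Riesz transforms, Cheng, Thalmaier and Wang \cite{CTW} deal with a similar lack of information. They use the Weitzenb\"ock formula and Kato's inequality to pass to a scalar Schr\"odinger operator. They then absorb the curvature term in an energy estimate by a positivity assumption on that operator, so that curvature is never differentiated. We apply this method to spinors. It gives topological restrictions with constants that survive collapse, and we show by examples that in dimension four these restrictions are complete up to homeomorphism.

Set $V=\frac14\max\{-\Scal,0\}$. The following notion is the one used in \cite{CTW}.

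\begin{definition}
The operator $\Delta-V+\ep$ is \emph{strongly positive with constant} $A\in[0,1)$ if
\begin{align}\label{SP}
\int_M(V-\ep)f^2\leq A\int_M|\nabla f|^2,\qquad f\in C^\infty(M).\tag{{\bf SP}}
\end{align}
\end{definition}

If $\Scal\geq-4\ep$, then \eqref{SP} holds with $A=0$. We start with a bound valid in all dimensions.

\begin{theorem}\label{thm-index}
Given $n\in4\mathbb N$, $K\geq0$ and $A\in[0,1)$, there is $\ep>0$ with the following property. Let $(M^n,g)$ be a closed connected spin manifold such that
\begin{enumerate}[\rm i)]
\item $\Ah(M)\neq0$;
\item condition \eqref{Ric} holds;
\item $\Delta-V+\ep$ is strongly positive with constant $A$.
\end{enumerate}
Then $\pi_1(M)$ is finite and $|\pi_1(M)|\cdot|\Ah(M)|\leq2^{n/2-1}$.
\end{theorem}

Write $M_k=K3\,\#\,k(S^2\times S^2)$. This manifold is spin, with $\Ah(M_k)=2$ and $b_2(M_k)=22+2k$. Our main result is the following classification.

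\begin{theorem}\label{thm-main}
\begin{enumerate}[\rm (a)]
\item Every four-manifold satisfying the assumptions of Theorem \ref{thm-index} is homeomorphic to $M_k$ for some $k\geq0$.
\item For every $k\geq0$, the smooth manifold $M_k$ is almost Ricci-flat.
\end{enumerate}
In particular, the Conjecture is false for every $K>0$. It remains false if its curvature assumptions are strengthened to $|\Ric|\leq\ep$.
\end{theorem}

The closest earlier construction is that of Anderson \cite{An92}, who obtained almost Ricci-flat four-manifolds by surgery on short circles, using the Riemannian Schwarzschild metric. On the short circles of a collapsed Kummer surface, that surgery destroys the spin structure. We carry out the surgery with the other framing, by inserting two Taub--NUT spaces of opposite orientations. Taub--NUT spaces of a single orientation appear in Foscolo's collapsing K3 metrics \cite{Fo19}, and Eguchi--Hanson spaces of both orientations in the work of Brendle and Kapouleas \cite{BK17}.

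Together with the positively Ricci curved examples of Sha and Yang \cite{SY93}, Theorem \ref{thm-main} settles the simply connected case of the existence problem up to homeomorphism. The necessity below is the bound of Gallot and Gromov. The new part is the sufficiency for signature $\pm16$.

\begin{corollary}\label{cor}
A closed simply connected smooth four-manifold is homeomorphic to a manifold with almost non-negative Ricci curvature if and only if it is not spin or its signature is $0$ or $\pm16$.
\end{corollary}

For $k=0$ the same method detects the smooth structure. Following Donaldson \cite{Do06}, we consider triples of closed two-forms on a four-manifold all of whose non-trivial real linear combinations are symplectic. Such a triple is called a \emph{hypersymplectic structure}.

\begin{theorem}\label{thm-hs}
There is $\ep>0$ such that every smooth manifold which is homeomorphic to $K3$ and has a metric with $\|\Ric\|_\infty\diam^2\leq\ep$ carries a hypersymplectic structure. In particular, it has a symplectic form with $c_1=0$.
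\end{theorem}

No volume bound is assumed here. The argument is a quantitative form of the equality case of the Hitchin--Thorpe inequality \cite{Hi74}. By Taubes \cite{Ta95}, zero is then the only Seiberg--Witten basic class. Hence the exotic K3 surfaces $E(2)_p$, with $p\geq3$ odd (see \cite{GS}), are not almost Ricci-flat.

One may also keep all the hypotheses of Kapovitch and Lott, raise the dimension, and ask for a Ricci-flat metric as the conclusion. This fails as well.

\begin{theorem}\label{thm-high}
For every $m\geq2$ there are constants $\Lambda,v>0$ and a closed simply connected spin manifold $M$ of dimension $4m$, with $\Ah(M)=2^m$, such that
\begin{enumerate}[\rm i)]
\item for every $\ep>0$, $M$ has a metric with $\diam\leq1$, $\vol\geq v$, $|\Ric|\leq\Lambda$ and $\Scal\geq-\ep$;
\item $M$ has no metric with $\Scal\geq0$, and in particular no Ricci-flat metric.
\end{enumerate}
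\end{theorem}

The proof glues in a family of Eguchi--Hanson spaces, as Joyce and Karigiannis \cite{JK21} do for $G_2$-manifolds, but our family is twisted by a homologically non-trivial map to $S^2$. The resulting negative scalar curvature is removed by a positive supersolution of a scalar Schr\"odinger operator.

We do not obtain a classification up to diffeomorphism in Theorem \ref{thm-main}. Nor do we decide whether $\Lambda$ can be taken arbitrarily small, with $v$ fixed, in Theorem \ref{thm-high}.

Section \ref{s2} contains the estimates for spinors. Theorems \ref{thm-index} and \ref{thm-main} and Corollary \ref{cor} are proved in Section \ref{s3}. Sections \ref{s4} and \ref{s5} are devoted to Theorems \ref{thm-hs} and \ref{thm-high}.

\section{Estimates for spinors}\label{s2}

\subsection{Preliminaries}

The half-spinor bundles $\Sp^\pm$ have complex rank $2^{n/2-1}$. We use the Lichnerowicz formula and Kato's inequality,
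\[
D^2=\nabla^*\nabla+\tfrac14\Scal,\qquad \big|\nabla|\psi|\big|\leq|\nabla\psi|;
\]
see \cite{LM}. Let $P_t=e^{-t\Delta}$ on a complete spin manifold with $\Ric\geq-K$. Semigroup domination \cite{HSU}, applied to spinors and to one-forms, gives
\begin{align}\label{dom}
|e^{-tD^2}\psi|\leq e^{nKt/4}P_t|\psi|,\qquad|\nabla P_tf|\leq e^{Kt}P_t|\nabla f|
\end{align}
for $\psi\in L^2$ and $f\in W^{1,2}$. By the Li--Yau estimate and the Bishop--Gromov inequality \cite[Chapter 5]{SC}, the heat kernel satisfies
\begin{align}\label{heat}
p_{2t}(x,x)\leq\frac{C(n,K)\,t^{-n/2}}{\vol B(x,1)},\qquad0<t\leq1.
\end{align}

\subsection{Pointwise estimates on the universal cover}

Let $\widetilde M$ be the universal cover of $M$, let $\Gamma=\pi_1(M)$, and put $v=\vol(M)$.

\begin{lemma}\label{lem-point}
Assume \eqref{Ric} and \eqref{SP}, and let $N\leq|\Gamma|$ be a positive integer. Then every harmonic $L^2$-spinor $\psi$ on $\widetilde M$ satisfies
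\[
\sup|\psi|\leq e^{nKt/4}\Big(1+CN^{3/2}t^{-n/4}\sqrt{\ep/(1-A)}\Big)\frac{\|\psi\|_2}{\sqrt{Nv}},\qquad0<t\leq1,
\]
where $C=C(n,K)$.
\end{lemma}

\begin{proof}
Given $f\in C_c^\infty(\widetilde M)$, apply \eqref{SP} to the Lipschitz function $(\sum_{\gamma\in\Gamma}f^2\circ\gamma)^{1/2}$ on $M$. This shows that \eqref{SP} holds on $\widetilde M$, for such $f$ and hence for all $f\in W^{1,2}$. Since $\widetilde M$ is complete with bounded curvature, $\psi\in W^{1,2}$ and
\[
\|\nabla\psi\|_2^2=-\tfrac14\int\Scal|\psi|^2\leq A\big\|\nabla|\psi|\big\|_2^2+\ep\|\psi\|_2^2.
\]
By Kato's inequality, $\|\nabla|\psi|\|_2^2\leq\ep(1-A)^{-1}\|\psi\|_2^2$.

Put $w=P_t|\psi|$. Then $\|w\|_2\leq\|\psi\|_2$, and $|\psi|\leq e^{nKt/4}w$ by \eqref{dom}. Closed unit balls of $\widetilde M$ project onto $M$, so they have volume at least $v$. Hence \eqref{dom} and \eqref{heat} give
\[
\|\nabla w\|_\infty\leq Ct^{-n/4}v^{-1/2}\sqrt{\ep/(1-A)}\,\|\psi\|_2.
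\]

Fix $x\in\widetilde M$. The elements of $\Gamma$ which move $x$ by at most $3$ generate $\Gamma$. Thus there are at least $N$ elements of word length at most $N-1$. The corresponding translates of the Dirichlet domain at $x$ lie in $B(x,3N)$, so this ball has volume at least $Nv$. It therefore contains a point where $w\leq\|\psi\|_2/\sqrt{Nv}$. We conclude that
$w(x)\leq\|\psi\|_2/\sqrt{Nv}+3N\|\nabla w\|_\infty$.
\end{proof}

\subsection{$L^p$-estimates in dimension four}\label{s23}

In this subsection $n=4$, condition \eqref{Ric} holds with $K=1$, and all integrals and norms refer to the normalized volume measure. The constants $C$ are universal. For a function $u$ with mean $\bar u$ we have
\begin{align}\label{sob}
\|u\|_4^2\leq C\big(\|\nabla u\|_2^2+\|u\|_2^2\big),\qquad\|u-\bar u\|_2\leq C\|\nabla u\|_2,\qquad\operatorname{osc}u\leq C\|\nabla u\|_8.
\end{align}
The first two are the usual Sobolev and Poincar\'e inequalities \cite{Ga83,SC}. The Poincar\'e inequality on balls and the Bishop--Gromov inequality give $|u_{B(x,r)}-u_{B(x,r/2)}|\leq Cr^{1/2}\|\nabla u\|_8$ for the means over balls. Summing over dyadic $r$ gives the third.

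Let $E$ be a Hermitian bundle with a metric connection. Let $\mathcal D$ be the twisted Dirac operator on $\Sp^+\otimes E$, and write $\mathcal D^*\mathcal D=\nabla^*\nabla+\mathcal R$.

\begin{lemma}\label{lem-Lp}
There is a universal $\ep_0>0$ such that, for every smooth section $s$ of $\Sp^+\otimes E$:
\begin{enumerate}[\rm (a)]
\item if $|\mathcal R|\leq1$, then $\|s\|_\infty\leq C(\|s\|_2+\|\mathcal Ds\|_8)$;
\item if $\|\mathcal R\|_2\leq\ep_0$, then $\|s\|_8\leq C(\|s\|_2+\|\mathcal Ds\|_4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\mathcal Ds$ and $p\geq2$. We have
\[
\operatorname{Re}\langle\nabla s,\nabla(|s|^{p-2}s)\rangle\geq|s|^{p-2}|\nabla s|^2,\qquad|\mathcal D(|s|^{p-2}s)|\leq2p|s|^{p-2}|\nabla s|.
\]
Pairing the Weitzenb\"ock formula with $|s|^{p-2}s$ and using Young's inequality, we get
\[
\int|s|^{p-2}|\nabla s|^2\leq4p^2\int|F|^2|s|^{p-2}+2\int|\mathcal R|\,|s|^p.
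\]
Kato's inequality and \eqref{sob}, applied to $|s|^{p/2}$, now yield
\begin{align}\label{moser}
\|s\|_{2p}^p\leq Cp^4\Big(\int|F|^2|s|^{p-2}+\int(1+|\mathcal R|)|s|^p\Big).
\end{align}

(a) Put $m_q=\max\{\|F\|_8,\|s\|_q\}$. By H\"older's inequality, \eqref{moser} gives $m_{2p}\leq(Cp^4)^{1/p}m_{4p/3}$. Iterating over $p=2(3/2)^j$, we find $\|s\|_\infty\leq Cm_{8/3}$. Since $\|s\|_{8/3}\leq\|s\|_\infty^{1/4}\|s\|_2^{3/4}$, the claim follows.

(b) For $p=4$, \eqref{moser} gives
\[
\|s\|_8^4\leq C\big(\|F\|_4^2\|s\|_4^2+\|s\|_4^4+\|\mathcal R\|_2\|s\|_8^4\big).
\]
For small $\ep_0$ the last term is absorbed. We conclude with $\|s\|_4\leq\|s\|_8^{2/3}\|s\|_2^{1/3}$.
\end{proof}

\section{Proof of Theorems \ref{thm-index} and \ref{thm-main}}\label{s3}

\subsection{The topological restrictions}

\begin{proof}[Proof of Theorem \ref{thm-index}]
Let $\ell=2^{n/2-1}$ and $N=\min\{|\Gamma|,\ell+1\}$. In Lemma \ref{lem-point}, choose first $t$ and then $\ep$, depending only on $n,K,A$, so that
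\[
\sup|\psi|^2\leq\frac{\theta}{Nv}\|\psi\|_2^2\qquad\text{for some fixed }\theta<1+\frac1\ell.
\]
Let $\Pi^\pm(x,y)$ be the kernel of the orthogonal projection onto the harmonic $L^2$-sections of $\Sp^\pm$ over $\widetilde M$. For a unit vector $\xi\in\Sp^\pm_x$, the number $\langle\Pi^\pm(x,x)\xi,\xi\rangle$ is the supremum of $|\langle\psi(x),\xi\rangle|^2$ over such sections of norm one. Hence $0\leq\tr\Pi^\pm(x,x)\leq\ell\theta/(Nv)$.

Atiyah's $L^2$-index theorem \cite{At76} states that
\[
\Ah(M)=\int_{\mathcal F}\big(\tr\Pi^+(x,x)-\tr\Pi^-(x,x)\big)\,dx
\]
for a fundamental domain $\mathcal F$. Thus $N|\Ah(M)|<\ell+1$, and so $N|\Ah(M)|\leq\ell$ by integrality. As $\Ah(M)\neq0$, we have $N\leq\ell$, which means that $N=|\Gamma|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (a)]
By Rokhlin's theorem, $\Ah(M)=-\sign(M)/8$ is even. Theorem \ref{thm-index} therefore shows that $M$ is simply connected and that $\sign(M)=-16$ for a suitable orientation. The intersection form is even. By Donaldson's theorems \cite{Do83,Do86}, a closed simply connected smooth spin four-manifold with $b^+\leq2$ has signature zero. Hence $b^+(M)=3+k$ with $k\geq0$. Indefinite even unimodular forms are classified by rank and signature, so $M$ has the intersection form of $M_k$. Freedman's theorem \cite{Fr82} completes the proof.
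\end{proof}

\subsection{The examples}\label{s32}

We first recall the Eguchi--Hanson metric \cite{EH79}. Identify $\R^4$ with the quaternions $\mathbb H$, with imaginary units $e_1,e_2,e_3$. Put $r=|q|$ and $E_i(q)=qe_i$, and let $\sigma_i$ be the forms on $S^3$ dual to the $E_i$. For $a>0$, the metric
\begin{align}\label{EH}
g_a=h^{-1}dr^2+r^2(\sigma_1^2+\sigma_2^2+h\sigma_3^2),\qquad h=1-a^4/r^4,
\end{align}
on $\{r>a\}/\pm1$ extends to a complete hyperk\"ahler metric on the total space $Z$ of $\mathcal O(-2)\to\C P^1$. The zero section is the set $\{r=a\}$, with the orbits of $E_3$ collapsed. The function $r^2$ is smooth on $Z$. On a fixed annulus, $g_a$ differs from the flat metric $g_0$ by $O(a^4)$ in $C^2$.

Let $T$ be a flat four-torus and let $\rho$ be small. Replace the $\rho$-balls around the sixteen singular points of $T/\pm1$ by $(Z,g_a)$, interpolating with $g_0$ on $\{\rho/2\leq r\leq\rho\}$. This is the Kummer construction \cite{GP79}. It gives a metric on $K3$ which is flat outside these balls and satisfies
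\begin{align}\label{kummer}
|\Ric|\leq C(\rho)\,a^4.
\end{align}

We also need the Gibbons--Hawking form of the Taub--NUT metric \cite{GH78}. Let $\Theta:\C^2\to\R^3$ be the quadratic Hopf map, so that $|\Theta(z)|=|z|^2$. Put $\lambda=\operatorname{Im}\sum\bar z_j\,dz_j$, and let $\eta_0=\lambda/|z|^2$ be the standard connection form. For $\delta>0$, $x=\Theta(z)$ and $\Phi=1+\delta/(2|x|)$, the metric
\begin{align}\label{TN}
\Phi\,|dx|^2+\delta^2\Phi^{-1}\eta_0^2=(4|z|^2+2\delta)|dz|^2-\frac{8(|z|^2+\delta)}{2|z|^2+\delta}\,\lambda^2
\end{align}
is smooth and Ricci-flat on $\C^2$.

\begin{proof}[Proof of Theorem \ref{thm-main} (b)]
\emph{Step 1: the piece to be inserted.} Let $U(1)$ act on $S^4\subset\C^2\times\R$ by scalar multiplication on $\C^2$. The action is free except at the two poles, and its orbit map is
\[
S^4\to S^3\subset\R^3\times\R,\qquad(z,t)\mapsto\big(\Theta(z),\,t\sqrt{1+|z|^2}\big).
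\]
Remove from $S^3$ a small open ball away from the poles, and let $N\subset S^4$ be the preimage of what remains. Identify the remaining part of $S^3$ with a closed round ball $U\subset\R^3$. We do this so that near each pole the orbit map $\pi:N\to U$ is $\Theta$ followed by a Euclidean isometry, which reverses orientation at one of the poles. Let $p_\pm\in U$ be the images of the poles.

Trivialize the circle bundle over a neighbourhood of the removed ball. This identifies a collar of $\partial N$ with the product of a collar of $\partial U$ and the circle. Fix, independently of $\delta$,
\begin{itemize}
\item a connection form $\eta$ over $U\setminus\{p_\pm\}$ which equals $\eta_0$ near both poles and is the product connection near $\partial U$;
\item a smooth function $W\geq0$ on $U\setminus\{p_\pm\}$ which equals $1/(2|x-p_\pm|)$ near $p_\pm$ and vanishes near $\partial U$.
\end{itemize}
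Define
\[
\gamma_\delta=(1+\delta W)\,\pi^*|dx|^2+\frac{\delta^2}{1+\delta W}\,\eta^2.
\]
Near $\partial N$ this is the flat product metric with a circle $S^1_\delta$ of length $2\pi\delta$. On fixed neighbourhoods of the poles it equals \eqref{TN}, so it is smooth and Ricci-flat there.

The rest of $N$ is covered by finitely many local trivializations. In each of them $\eta=d\varphi+\beta$, where $\beta$ is a fixed smooth form on the base. With the coordinate $\tau=\delta\varphi$,
\[
\gamma_\delta=(1+\delta W)|dx|^2+(1+\delta W)^{-1}(d\tau+\delta\beta)^2.
\]
The coefficients are independent of $\tau$ and differ from the Euclidean ones by $O(\delta)$ in $C^2$. Hence $|\Ric(\gamma_\delta)|\leq C\delta$ on $N$. Moreover $\diam(N,\gamma_\delta)\leq C$ for $\delta\leq1$, because $\sqrt W$ is integrable along segments ending at $p_\pm$.

\emph{Step 2: the metrics.} Take $T=(\R^3/\Z^3)\times S^1_\delta$, and fix disjoint closed round balls $U_1,\dots,U_k\subset(0,\frac12)^3$. The sets $U_j\times S^1_\delta$ embed disjointly into the regular part of $T/\pm1$. Given $\delta$, choose $\rho<\delta$ so small that the sixteen balls of the Kummer construction miss these sets. Then choose $a$ so small that the bound in \eqref{kummer} is at most $\delta$.

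Replace each $U_j\times S^1_\delta$ by the manifold $(N,\gamma_\delta)$ of Step 1, with $U=U_j$. We obtain a closed manifold $M'$ with a smooth metric such that
\[
|\Ric|\leq C_k\,\delta,\qquad\diam\leq C_k.
\]
It remains to show that $M'$ is diffeomorphic to $M_k$.

\emph{Step 3: the topology.} The manifold $N$ is the complement of a tubular neighbourhood of a circle in $S^4$, so $N\cong D^2\times S^2$. By the choice of trivialization, the gluing map extends to a diffeomorphism between that tubular neighbourhood and $U_j\times S^1$. Thus $M'$ arises from $K3$ by surgery on $k$ framed circles. Since $K3$ is simply connected, $M'$ is the connected sum of $K3$ with $k$ oriented $S^2$-bundles over $S^2$ \cite[Section 5.2]{GS}. If $M'$ is spin, then all these bundles are trivial.

There are two spin structures on $S^2\times S^1$, and the rotation of the circle lifts to exactly one of them. We check that this one is induced from both sides.

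At a pole of $S^4$, the isotropy representation is the loop $e^{i\varphi}\,\mathrm{Id}$ in $U(2)$. Its determinant has degree two, so the loop is null-homotopic in $SO(4)$. Hence the action lifts to the spin structure of $S^4$, and so to that of $N$.

On the flat part of the Kummer surface, the form $dz_1\wedge dz_2$ is the restriction of a nowhere vanishing holomorphic two-form on $K3$. The spin structure of $K3$ is therefore induced there by the flat $SU(2)$-structure. On $U_j\times S^1_\delta$ this structure has a global frame which is invariant under rotation of the circle. So the rotation lifts on this side too.

The spin structures therefore agree along the gluing hypersurfaces. Hence $M'$ is spin and $M'\cong M_k$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Being spin and the absolute value of the signature are homotopy invariants. Necessity therefore follows from Theorem \ref{thm-main} (a).

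Conversely, by \cite{Do83,Fr82}, a manifold which is not spin is homeomorphic to a connected sum of copies of $\C P^2$ and $\overline{\C P}{}^2$. A spin manifold of signature zero is homeomorphic to $S^4$ or to a connected sum of copies of $S^2\times S^2$. All of these have metrics of positive Ricci curvature \cite{SY93}. A spin manifold of signature $\pm16$ is homeomorphic to some $M_k$, as shown above, and Theorem \ref{thm-main} (b) applies.
\end{proof}

\section{Proof of Theorem \ref{thm-hs}}\label{s4}

We use the conventions of Subsection \ref{s23}, with $\diam=1$ and $|\Ric|\leq\ep$. Orient $M$ so that its signature is $-16$. Then $M$ is spin, $b^+=3$, and the space $\mathcal H$ of harmonic sections of $\Sp^+$ has complex dimension at least two.

\begin{lemma}\label{lem-frame}
If $\ep$ is small enough, then every $\psi\in\mathcal H$ with $\|\psi\|_2=1$ satisfies
\[
\|\nabla\psi\|_8\leq C\sqrt\ep,\qquad\big\||\psi|-1\big\|_\infty\leq C\sqrt\ep.
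\]
In particular $\dim_\C\mathcal H=2$, and an orthonormal basis $\psi_1,\psi_2$ of $\mathcal H$ is an almost orthonormal frame of $\Sp^+$ at every point.
\end{lemma}

\begin{proof}
The Gauss--Bonnet and signature formulas give
\[
0=2\chi(M)+3\sign(M)=\frac{\vol(M)}{4\pi^2}\int\Big(2|W^+|^2+\frac{\Scal^2}{24}-\frac{|\Ric_0|^2}2\Big),
\]
where $W^+$ is the self-dual Weyl tensor and $\Ric_0$ is the trace-free Ricci tensor. Hence $\|W^+\|_2\leq C\ep$.

Take $E=T^*M\otimes\C$. On $\Sp^+\otimes E$, only the self-dual part of the curvature two-form of $E$ enters the Weitzenb\"ock formula. This part is determined by $W^+$ and $\Ric$. Therefore $\|\mathcal R\|_2\leq C\ep$.

Lemma \ref{lem-Lp} (a), for the untwisted operator, gives $\|\psi\|_\infty\leq C$. The Lichnerowicz formula gives $\|\nabla\psi\|_2\leq C\sqrt\ep$. For an orthonormal frame $(f_i)$ and a vector $X$,
\[
\mathcal D(\nabla\psi)(X)=\nabla_XD\psi+\sum_if_i\cdot R(f_i,X)\psi=\pm\tfrac12\Ric(X)\cdot\psi,
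\]
the sign depending on conventions. Lemma \ref{lem-Lp} (b) with $s=\nabla\psi$ now gives the first estimate. The second follows from Kato's inequality and \eqref{sob}.

The evaluation maps $\mathcal H\to\Sp^+_x$ are thus almost isometric. As $\Sp^+$ has rank two, they are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hs}]
Let $\omega$ be a real harmonic self-dual two-form with $\|\omega\|_2=1$. We show that $\omega$ has no zero.

Put $\phi=\omega\cdot\psi_1$. This is a section of $\Sp^+$ with $|\phi|=\sqrt2\,|\omega|\,|\psi_1|$. Since $(d+d^*)\omega=0$,
\[
D\phi=\sum_if_i\cdot\omega\cdot\nabla_{f_i}\psi_1.
\]
By Lemmas \ref{lem-Lp} (a) and \ref{lem-frame},
\[
\|\omega\|_\infty\leq C\|\phi\|_\infty\leq C+C\sqrt\ep\,\|\omega\|_\infty.
\]
For small $\ep$ we get $\|\omega\|_\infty\leq C$, and hence $\|D\phi\|_8\leq C\sqrt\ep$. The Lichnerowicz formula then gives $\|\nabla\phi\|_2\leq C\sqrt\ep$.

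Write $\phi=c_1\psi_1+c_2\psi_2$ with uniformly bounded functions $c_j$. From
\[
\sum_jdc_j\otimes\psi_j=\nabla\phi-\sum_jc_j\nabla\psi_j
\]
we obtain $\|dc_j\|_2\leq C\sqrt\ep$. Let $\phi_0\in\mathcal H$ be obtained by replacing each $c_j$ by its mean. By \eqref{sob}, $\|\phi-\phi_0\|_2\leq C\sqrt\ep$. Since $D(\phi-\phi_0)=D\phi$, Lemma \ref{lem-Lp} (a) improves this to
\[
\|\phi-\phi_0\|_\infty\leq C\sqrt\ep.
\]
For small $\ep$ we have $\|\phi_0\|_2\geq1$, so $|\phi_0|\geq\frac12$ everywhere by Lemma \ref{lem-frame}. Hence $\phi$ and $\omega$ have no zero.

As $\omega\wedge\omega=|\omega|^2\,d\!\vol$, every non-zero harmonic self-dual form is symplectic. A basis of this three-dimensional space is therefore a hypersymplectic structure. The canonical bundle of the first form is its orthogonal complement in $\Lambda^+$, and the other two forms trivialize it.
\end{proof}

\section{Proof of Theorem \ref{thm-high}}\label{s5}

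We first treat $m=2$. Let $B$ be an elliptic K3 surface with a fixed Ricci-flat metric $g_B$ and elliptic fibration $f:B\to S^2$. We identify $S^2$ with $Sp(1)/U(1)$, where $U(1)=\{e^{te_3}\}$. The pull-back $u$ of the generator of $H^2(S^2)$ is non-zero in $H^2(B;\R)$.

\subsection{A twisted family of Eguchi--Hanson spaces}

Right multiplication by $U(1)$ acts isometrically on $(Z,g_a)$. Let $\mathcal Z\to B$ be the bundle with fibre $Z$ associated with the principal bundle $f^*Sp(1)$. A local lift $s$ of $f$ to $Sp(1)$ trivializes $\mathcal Z$; call the fibre coordinate $z$. Then $q=zs^{-1}$ does not depend on the lift, and it identifies $\{r>a\}\subset\mathcal Z$ with $B\times(\{|q|>a\}/\pm1)$.

Write $s^{-1}ds=\sum_i\alpha_ie_i$. In the coordinate $z$, the product connection $dq=0$ lifts a vector $\xi\in TB$ to $\xi+\sum_i\alpha_i(\xi)E_i$. This lift is singular on $\{r=a\}$, and we replace it by
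\begin{align}\label{lift}
\xi^H=\xi+\sum_i\alpha_i(\xi)Y_i,\qquad Y_1=\sqrt h\,E_1,\quad Y_2=\sqrt h\,E_2,\quad Y_3=E_3.
\end{align}
The two lifts differ by the vector field $(\sqrt h-1)\,q\,s(\alpha_1(\xi)e_1+\alpha_2(\xi)e_2)s^{-1}$, which is independent of $s$. So \eqref{lift} is globally defined.

The parallel complex structures $J_i$ of $g_a$ map $\nabla r$ to a multiple of $E_i$. Since $|\nabla r|=\sqrt h$, we have $Y_i=\pm J_i\nabla(r^2/2)$. In particular the $Y_i$ are smooth on $Z$.

Let $G_a$ be the metric on $\mathcal Z$ for which $\mathcal Z\to(B,g_B)$ is a Riemannian submersion with fibres $(Z,g_a)$ and horizontal lifts \eqref{lift}. Put $\varrho=r/a\geq1$.

\begin{lemma}\label{lem-curv}
There is a constant $C$ independent of $a\in(0,\frac14)$ such that, on $\{r\leq1\}$,
\[
|\Ric(G_a)|\leq C\varrho^{-4},\qquad\Scal(G_a)\geq-C\varrho^{-8}.
\]
Moreover, the function $w=a^4/r^2$ satisfies $\Delta w=8\varrho^{-8}$ and $a^{-2}w+a^{-1}|\nabla w|+|\Hess w|\leq C$ there.
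\end{lemma}

\begin{proof}
On $(Z,g_a)$, a function of $r$ satisfies
\begin{align}\label{radial}
\Delta F(r)=-r^{-3}(r^3hF')'.
\end{align}
So $\Delta r^2$ is constant. As $g_a$ is Ricci-flat and $J_i$ is parallel, it follows that $\nabla^*\nabla Y_i=0$. Also $\operatorname{div}Y_i=0$, because $J_i$ is skew and the Hessian of $r^2$ is symmetric. Consequently $\mathcal L_{Y_i}g_a$ is trace-free and divergence-free.

Let $\mathcal T$ and $\mathcal A$ be O'Neill's tensors of the submersion. The second fundamental form of a fibre in the direction $\xi^H$ is
\[
\mathcal T_\xi=-\tfrac12\sum_i\alpha_i(\xi)\,\mathcal L_{Y_i}g_a.
\]
Thus the fibres are minimal, and $\mathcal T_\xi$ is divergence-free along each fibre.

Next, $[Y_1,Y_2]=2hY_3$, $[Y_2,Y_3]=2Y_1$ and $[Y_3,Y_1]=2Y_2$. With the Maurer--Cartan equation for $s^{-1}ds$, this gives
\[
\mathcal A(\xi,\zeta)=\tfrac12[\xi^H,\zeta^H]^{\rm vert}=(h-1)\,(\alpha_1\wedge\alpha_2)(\xi,\zeta)\,Y_3.
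\]

The dilation $q\mapsto aq$ identifies $(Z,a^2g_1)$ with $(Z,g_a)$ and preserves the $Y_i$. The tensors $g_1-g_0$ and $\mathcal L_{Y_i-E_i}g_0$ are $O(r^{-4})$ at infinity, together with their derivatives along $r\partial_r$ and the $E_j$. The $E_i$ are Killing fields of $g_0$. Hence, in the norm of $g_a$,
\[
|\mathcal L_{Y_i}g_a|+|\mathcal L_{Y_j}\mathcal L_{Y_i}g_a|\leq C\varrho^{-4},\qquad|(h-1)Y_3|+|[Y_j,(h-1)Y_3]|\leq Cr\varrho^{-4}.
\]
We cover $B$ by finitely many charts with fixed lifts $s$. Then $\mathcal T$, $\mathcal A$ and their Lie derivatives along the lifts of the coordinate fields are $O(\varrho^{-4})$ on $\{r\leq1\}$.

We now apply O'Neill's formulas \cite[9.36 and 9.37]{Be}. The base and the fibres are Ricci-flat, and the fibres are minimal. So $\Scal=-|\mathcal A|^2-|\mathcal T|^2$. The Ricci tensor is a sum of terms of three kinds: quadratic expressions in $\mathcal A$ and $\mathcal T$, horizontal covariant derivatives of $\mathcal A$ and $\mathcal T$, and the fibrewise divergence of $\mathcal T_\xi$. The last of these vanishes. Horizontal covariant derivatives differ from the Lie derivatives above by quadratic terms and by terms of size $O(|\mathcal A|+|\mathcal T|)$. This proves the curvature bounds.

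Finally, $\xi^Hr=0$ and the fibres are minimal, so $\Delta w$ may be computed on the fibres. By \eqref{radial} it equals $8\varrho^{-8}$. Since $w=a^2\varrho^{-2}$, scaling gives the bounds for $w$, for $\nabla w$ and for the fibrewise Hessian. The other components of $\Hess w$ are $O((|\mathcal A|+|\mathcal T|)|\nabla w|)$.
\end{proof}

\subsection{The metrics}

Let $X=(\mathbb H/8\Z^4)/\pm1$. Resolve fifteen of its singular points as in Subsection \ref{s32}, with $\rho=1$. Call the resulting orbifold $X'$; its remaining singular point is $0$. In $B\times X'$, replace $B\times\{r\leq1\}$ by $\{r\leq1\}\subset\mathcal Z$, using the coordinate $q$. We obtain a closed eight-manifold $M$, which is a bundle over $B$ with fibre $K3$. Its diffeomorphism type does not depend on $a$.

On $\{\frac12\leq r\leq1\}$, the metric $G_a$ differs from $g_B+g_0$ by $O(a^4)$ in $C^2$. Interpolating there, we get a metric $G$ on $M$ which equals $G_a$ on $\{r\leq\frac12\}$ and has $|\Ric|\leq Ca^4$ elsewhere.

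Let $\chi(r)$ be a fixed cut-off function, equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq1$. For a constant $L>0$, put
\[
\varphi=1+L\chi w,\qquad G'=\varphi^{2/3}G.
\]
Then
\[
\Scal(G')=\varphi^{-5/3}\big(\tfrac{14}3\Delta\varphi+\Scal(G)\,\varphi\big).
\]
Fix $L$ large, independently of $a$. By Lemma \ref{lem-curv}, for small $a$ the bracket is at least $(\frac{112}3L-2C)\varrho^{-8}\geq0$ on $\{r\leq\frac12\}$. Elsewhere it is $O(a^4)$.

The same lemma shows that $\varphi\to1$ uniformly as $a\to0$, with bounded gradient and Hessian. Hence $|\Ric(G')|\leq C$ and $\Scal(G')\geq-Ca^4$. The diameter stays bounded, and the volume tends to $\vol(B)\vol(X)>0$. After a fixed rescaling, this proves assertion i) for $m=2$.

\subsection{The topology}

\begin{lemma}\label{lem-top}
The manifold $M$ is simply connected and spin, and $\Ah(M)=4$. The quartic form $Q(x)=\int_Mx^4$ on $H^2(M;\R)$ is not a product of two quadratic forms.
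\end{lemma}

\begin{proof}
The base and the fibre are simply connected, hence so is $M$. The class $w_2(M)$ vanishes on the fibre, so by the Serre spectral sequence it is pulled back from $B$. The section $B\times\{x\}$, with $x\in X'$ in the region $r>1$, has trivial normal bundle, and $B$ is spin. Hence $w_2(M)=0$.

By construction, the bundle $M\to B$ is the pull-back under $f$ of a $K3$-bundle over $S^2$. The fibre integral of the $\Ah$-class of its vertical tangent bundle has components only in degrees divisible by four, and it is pulled back from $S^2$. It therefore equals the constant $\Ah(K3)=2$. This gives $\Ah(M)=2\Ah(B)=4$.

Let $\Sigma=\{r=a\}\subset\mathcal Z$, and let $e$ be its Poincar\'e dual in $M$. The group $U(1)$ acts trivially on the zero section of $\mathcal O(-2)$ and with weight two on its fibres. Therefore
\[
\Sigma=B\times\C P^1,\qquad e|_\Sigma=-2\kappa\pm2u,
\]
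where $\kappa$ is the positive generator of $H^2(\C P^1)$.

Collapsing $\Sigma$ to $B\times\{0\}$ gives a map $M\to B\times X'$ of degree one. By the Leray--Hirsch theorem,
\[
H^2(M;\R)=H^2(B;\R)\oplus H^2(X';\R)\oplus\R e.
\]
Let $q_B$ and $q'$ be the intersection forms on the first two summands. They have ranks $22$ and $21$. Classes from $X'$ restrict to zero on $\Sigma$, so their products with $e$ vanish. Using $u^2=0$, we compute, for $b\in H^2(B;\R)$ and $y\in H^2(X';\R)$,
\[
Q(b+y+te)=6\,q_B(b)\big(q'(y)-2t^2\big)\mp32\,t^3\int_Bu\,b.
\]

Suppose that $Q=Q_1Q_2$ with quadratic forms $Q_1,Q_2$. If both have degree one in $y$, then $q'$ is a product of two linear forms, which its rank excludes. So one factor is independent of $y$. That factor divides both $q_B(b)$ and $t^3\int_Bu\,b$. This is impossible, because $q_B$ is irreducible and $u\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-high}]
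For $m\geq2$ let $M^{(m)}=M\times(K3)^{m-2}$, with a fixed Ricci-flat metric on the additional factors. This manifold is simply connected and spin, has $\Ah=2^m$, and satisfies i).

Suppose that it has a metric with $\Scal\geq0$. Its harmonic spinors are then parallel, so the metric is Ricci-flat. By de Rham's theorem, $M^{(m)}$ is a Riemannian product of closed, simply connected, irreducible Ricci-flat spin manifolds. Each factor has non-zero $\Ah$-genus, so it has dimension $4d$ for some $d$ and carries a parallel spinor.

By Wang's theorem \cite{Wa89}, the holonomy of such a factor is $SU(2d)$, $Sp(d)$ or, for $d=2$, $Spin(7)$. The space of parallel spinors has dimension $2$, $d+1$ or $1$, respectively. Hence $|\Ah|\leq2^d$ for this factor, with equality only if $d=1$. Since $\Ah(M^{(m)})=2^m$, all factors have $d=1$ and are K3 surfaces.

It follows that the polynomial $x\mapsto\int x^{2m}$ on $H^2(M^{(m)};\R)$ is a product of $m$ irreducible quadratic forms. On the other hand, it is a non-zero constant multiple of the product of $Q$ with $m-2$ quadratic forms. By unique factorization, $Q$ is a product of two quadratic forms. This contradicts Lemma \ref{lem-top} and proves ii).
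\end{proof}

\end{document}
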